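# Pure images of log canonical singularities are of log canonical type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a pure image of a complex singularity of log canonical type is of log canonical type. This answers a question of Zhuang, including its version for pairs. It also answers the question of Braun, Greb, Langlois and Moraga on reductive quotients. No ℚ-Gorenstein hypothesis is needed.

## 1. Introduction

We work over ℂ, and divisors have rational coefficients. A pair $(X,\Gamma)$, with $X$ normal and $\Gamma\ge0$, is *of lc type* if Zariski locally there is $\Theta\ge\Gamma$ such that $(X,\Theta)$ is log canonical (lc). A ring map $R\to S$ is *pure* if it stays injective after tensoring with any $R$-module. Split inclusions are pure, and so are inclusions of rings of invariants of reductive groups.

### Previous results

Rational singularities descend under pure maps [Bou], and so do Du Bois singularities [Kov, GM]. Descent of klt type was proved by Schoutens [Sch] for ℚ-Gorenstein rings, by Braun–Greb–Langlois–Moraga [BGLM] for reductive quotients, and by Zhuang [Zhu] in general.

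The lc case was posed in [BGLM, Question 8.5] and [Zhu, Questions 2.11 and 2.13]. Let $Y\to X$ be pure, with $Y$ of lc type. To my knowledge, the best previous results show that $X$ is lc in the following cases.

- $K_X$ is Cartier (Godfrey–Murayama [GM]).
- $K_X$ is ℚ-Cartier, and either $Y$ has a boundary with no non-klt centre dominating $X$, or the non-klt-type locus of $Y$ has dimension at most one (Takagi–Yamaguchi [TY], who also treat pairs).
- Both rings are ℚ-Gorenstein and the weak ordinarity conjecture holds (Yamaguchi [Yam]).

Bakker–Filipazzi–Mauri–Tsimerman [BFMT] proved descent along proper lc-trivial fibrations. They note that this was one of the missing ingredients for reductive quotients.

### New results

**Theorem A.** *Let $f:Y\to X$ be a morphism of normal varieties, and let $y\in Y$ be a closed point with image $x$. Assume that $\mathcal O_{X,x}\to\mathcal O_{Y,y}$ is pure. Let $(Y,\Delta)$ be lc. Let $\Gamma\ge0$ be a divisor on $X$ such that $\Delta\ge f^*\Gamma$ over the codimension one points of $X$. Then $(X,\Gamma)$ is of lc type near $x$.*

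**Corollary.** *Let $f:Y\to X$ be a pure morphism of affine varieties.*

1. *If $Y$ is of lc type, so is $X$.*
2. *If $\Gamma\ge0$ and $(Y,f^*\Gamma)$ is of lc type, where $f^*$ is the cycle-theoretic pullback, then $(X,\Gamma)$ is of lc type. In particular, it is lc when $K_X+\Gamma$ is ℚ-Cartier.*
3. *The quotient of an affine variety of lc type by a reductive group is of lc type.*

Indeed, a pure subring of a normal domain is normal. Over each closed point $x$ there is a closed point $y$ at which the local map is pure [HH, Lemma 2.2].

### Method

To prove that quasi-log canonical pairs are Du Bois, Fujino and Liu [FL1] use Hodge-theoretic semipositivity in place of a boundary. It gives a presentation $K+B+M$ on a resolution, with $B\le1$, $B^{<0}$ exceptional and $M$ nef. They then use vanishing and induction over strata to obtain a splitting.

We use the same presentation, but we start from the splitting. Purity gives a rank one quotient of a semipositive direct image, and this quotient is our $M$. Vanishing and induction over strata then turn $M$ into a boundary. Such quotients need not be semiample, by Keel's example [Kee]. The following weaker property suffices.

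Let $M$ be a nef ℚ-Cartier divisor on a projective variety $T$. A curve $C$ is *$M$-trivial* if $M\cdot C=0$. An *$M$-class* is an equivalence class of points joined by chains of $M$-trivial curves.

**Definition.** $M$ is *tame* if the following hold.

- **(T1)** If $W\subset T$ is a subvariety and $M|_W$ is not big, then a general point of $W$ lies on an $M$-trivial curve in $W$.
- **(T2)** Every $M$-class $\mathfrak C$ is closed. Some Cartier multiple of $M$ has a nowhere vanishing set-theoretic section over $\mathfrak C$ whose pullback to every smooth projective curve mapping to $\mathfrak C$ is regular.

**Theorem B.** *Let $\pi:(\mathcal Y,\mathcal D)\to T$ be a stable family over a smooth projective variety, and put $L=K_{\mathcal Y/T}+\mathcal D$. Let $m$ be even, with $mL$ Cartier and $\pi$-very ample. Then every line bundle quotient of $\pi_*\mathcal O(mL)$ is tame.*

**Theorem C.** *Let $T$ be smooth and projective. Let $B$ have simple normal crossing (snc) support and coefficients at most $1$. Suppose $K_T+B+M\sim_{\mathbb Q}0$ with $M$ tame. Then there is a sub-lc pair $(T,\Theta)$ with*
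$$K_T+\Theta\sim_{\mathbb Q}0,\qquad \Theta\ge B-\lceil -B^{<1}\rceil .$$

Section 3 deduces Theorem A from Theorems B and C, which are proved in Sections 4 and 5.

Tameness is modelled on the integrability and torsion monodromy conditions of [BFMT]. The use of sources and transcendental Hodge structures to check it also follows [BFMT] and [FlL]. Section 5 adapts Kawamata's treatment of nef and abundant divisors on normal crossing varieties [Kaw].

## 2. Results used

A *stratum* of a semi-log canonical (slc) pair is an irreducible component or an slc centre. For a stratum $Z$, we write $Z^\nu$ for its normalization and $\partial Z$ for the union of the strata properly contained in it. A *stable pair* is a projective slc pair with ample log canonical divisor. It may be disconnected.

**(F1) Stable families** [Kol3, Chapters 4 and 8; KP; Fuj3; PX, §2]. Let $\pi:(\mathcal Y,\mathcal D)\to W$ be a stable family, with $W$ smooth and projective, and put $L=K_{\mathcal Y/W}+\mathcal D$.

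- (a) The pair $(\mathcal Y,\mathcal D+\pi^*E)$ is slc for every reduced snc divisor $E$. The strata of $(\mathcal Y,\mathcal D)$ dominate $W$ and are equidimensional over it.
- (b) The divisor $L$ is nef. For $m$ as in Theorem B and $k\ge1$, the sheaf $\pi_*\mathcal O(kmL)$ is a nef vector bundle, compatible with base change.
- (c) Stable pairs have finite automorphism groups, and stable limits are unique. After a generically finite base change, a stable pair over $\mathbb C(W)$ extends to the pullback of a stable family of maximal variation over a smooth projective variety.
- (d) If the family has maximal variation and lc generic fibre, then $L$ is big.

**(F2) Unions of strata** [Fuj1]. The scheme-theoretic intersection of two unions of strata of an slc pair $(Y,D)$ is a reduced union of strata. Let $U$ be a union of strata, $\pi$ a projective morphism, and $H$ a Cartier divisor with $H-(K_Y+D)$ $\pi$-ample. Then $R^i\pi_*(I_U(H))=0$ for $i>0$.

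**(F3) Sources** [Kol1; Kol2, §4.5]. Let $Z$ be a stratum of a projective slc pair $(Y,D)$. On a dlt modification of the normalization, choose a stratum $\mathcal S$ minimal among those dominating $Z$, with its different $D_{\mathcal S}$. This is a *source* of $Z$. Let $g:\mathcal S\to Z^\nu$ be the induced map.

For general $z\in Z$, a connected component $F(z)=(F,D_F)$ of $g^{-1}(z)$ is a klt Calabi–Yau pair. If $m$ is even and $m(K_Y+D)$ is Cartier, residues give
$$\mathcal O(m(K_Y+D))|_z\simeq H^0\big(F,m(K_F+D_F)\big)\otimes(\omega_Z|_z)^{\otimes m}.\tag{2.1}$$
Any two choices of $F(z)$ are crepant birational, compatibly with (2.1). Sources and residues are unchanged by crepant birational modification and by adjunction to a larger stratum. Under such adjunction, the preimage of a stratum in the Stein factorization is a union of images of strata [Kol2, 4.42].

These statements are proved in the references for lc pairs. They pass to slc pairs because the normalization identifies points by the equivalence relation generated by the conductor involution. That involution preserves differents and even residues [Kol2, Chapter 5].

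**(F4) Adjunction.** By the uniqueness in (F3), the canonical bundle formula for $g$ descends from its Stein factorization to $Z^\nu$:
$$(K_Y+D)|_{Z^\nu}\sim_{\mathbb Q}K_{Z^\nu}+B_Z+N_Z .$$
Here $B_Z\ge0$, and $1-\operatorname{coeff}_PB_Z$ is the lc threshold of $g^*P$ over the generic point of $P$.

The moduli b-divisor $N_Z$ has the following description [Amb, proof of Theorem 3.3]. Over a dense open set, resolutions $\widetilde F(z)$ of the canonical cyclic covers of the pairs $F(z)$ form a smooth projective family. The tautological top form spans an eigenspace of $H^{d,0}(\widetilde F(z))$, where $d=\dim F$. After a generically finite base change with unipotent local monodromy, $N_Z$ is the canonical extension of this *Hodge line*. In particular, it commutes with base changes meeting that open set.

The moduli b-divisor of an lc-trivial fibration with generically effective boundary is b-semiample [BFMT, Theorem 1.5]. So for some $k\ge2$, the b-divisor $kN_Z$ is the pullback of a hyperplane under a rational map $p_Z:Z^\nu\dashrightarrow\mathbb P^n$. A *general moduli divisor* is
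$$G=\frac1{kr}\sum_{a=1}^r p_Z^*H_a ,$$
where the $H_a$ are general hyperplanes.

The pair $(Z^\nu,B_Z+G)$ is lc. Its lc centres are the images of those of $\mathcal S$. They map onto the strata in $\partial Z$, and their union is the preimage of $\partial Z$. By the normalization theorem of Fujino–Liu [FL2], the multiplier ideal $\mathcal J(B_Z+G)$ pushes forward to the ideal of $\partial Z$ in $Z$.

**(F5) Calabi–Yau pairs.** A fibration in klt Calabi–Yau pairs over a projective curve, with moduli part of degree zero, is generically a product after a finite base change [Amb, Theorem 3.3]. The crepant birational self-maps of a klt Calabi–Yau pair $(F,D_F)$ act on $H^0(F,m(K_F+D_F))$ through a finite group [FG].

**(F6) Weak positivity** [Vie]. Let $\pi:Z\to W$ be a surjection of smooth projective varieties. Let $D$ be Cartier with
$$D\sim_{\mathbb Q}K_{Z/W}+\Phi+\pi^*H,$$
where $\Phi$ is snc with coefficients in $[0,1)$. If there is a nonzero map $\pi_*\mathcal O(D)\to\mathcal O(M)$, then $M-H$ is pseudoeffective.

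This form follows from Viehweg's theorem by the usual covering tricks. A cover of $W$ branched in general position makes $H$ integral. A cyclic cover of $Z$ then exhibits $\pi_*\mathcal O(D-\pi^*H)$ as a summand of the direct image of a relative canonical sheaf.

**(F7) The Ambro–Fujino theorems** [Fuj2, §§5.6–5.7]. Let $(Y,\Phi)$ be a projective snc pair, possibly reducible, with $\Phi$ a boundary. Let $h:Y\to P$ be a morphism to a projective variety. Let $H$ be Cartier with $H\sim_{\mathbb Q}K_Y+\Phi+h^*D$.

Then every associated point of $R^jh_*\mathcal O(H)$ is the generic point of the image of a stratum. If all strata dominate $P$ and $D$ is nef and big, then $H^i(P,R^jh_*\mathcal O(H))=0$ for $i>0$.

## 3. Proof of Theorem A

**Lemma 3.1.** *Tameness is preserved by pullback along morphisms of projective varieties. If $\rho:T_1\to T_0$ is a quotient by a finite group and $\rho^*M$ is tame, then $M$ is tame.*

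*Proof.* The condition on $W$ in (T1) is invariant under generically finite surjections. It is automatic for a pullback along a map with positive-dimensional general fibres. This gives (T1) in both cases.

The classes of a pullback are the connected components of the preimages of classes, and the sections in (T2) pull back.

For the quotient, every class in $T_0$ is the image of a class $\mathfrak C\subset T_1$, so it is closed. Multiply the translates of the section on $\mathfrak C$ by the elements of the stabilizer of $\mathfrak C$. The product descends set-theoretically. Its regularity on a curve can be checked after a finite cover that lifts to $\mathfrak C$. ∎

We now prove Theorem A, assuming Theorems B and C.

**Step 1: the splitting.** We may assume that $X$ and $Y$ are affine. Put $R=\mathcal O_{X,x}$ and $K=\mathbb C(X)$. Purity implies that $f$ is dominant.

Choose a normal projective compactification $\bar X$. By [HX, Corollary 1.2], $(Y,\Delta)$ is an open subset of a projective lc pair $(\bar Y,\bar\Delta)$ with a morphism $f:\bar Y\to\bar X$. After adding a general sufficiently ample divisor to $\bar\Delta$, we may assume that $K_{\bar Y}+\bar\Delta$ is ample.

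The generic fibre of $f$ is now a stable pair. By (F1c), over a finite Galois extension $K_1/K$ with group $\mathfrak g$, it extends to a stable family $\pi:(\mathcal Y,\mathcal D)\to T_1$. We take $T_1$ to be a smooth projective $\mathfrak g$-equivariant model of $K_1$ mapping to $\bar X$. Choose $m$ as in Theorem B, and such that $m(K_{\bar Y}+\bar\Delta)$ is Cartier and free. Put $V=\pi_*\mathcal O(mL)$.

Let $\mathcal F$ be the stalk at $x$ of $f_*\mathcal O(m(K_{\bar Y}+\bar\Delta))$. Its elements are rational $m$-canonical forms. Choose a global section $s$ of $m(K_{\bar Y}+\bar\Delta)$ not vanishing at $y$. Choose $0\ne c\in R$ with $\operatorname{div}c\ge\Gamma$ near $x$, and put
$$\mathcal N=c^{-m}\mathcal F\cap\mathcal O_{Y,y}\,s .$$
This is a finitely generated $R$-module containing $\mathcal F$. The inclusion $Rs\subset\mathcal N$ is pure and has finitely presented cokernel, so it splits. We obtain an $R$-linear map
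$$\varphi:\mathcal N\to R,\qquad\varphi(s)=1.$$
Extend it linearly to $\mathcal F_{K_1}=\mathcal F\otimes_RK_1$.

Fix a nonzero rational top form $\theta$ on $X$. Multiplication by $\theta^m$ identifies the generic fibre of $V$ with $\mathcal F_{K_1}$. After an equivariant blow-up of $T_1$, the fractional ideal $\varphi(V\theta^m)$ is invertible. Write it as $\mathcal O(mM_1)$. By Theorem B, $M_1$ is tame.

**Step 2: a valuative formula.** For a rational $j$-canonical form $\sigma$ and a divisorial valuation $w=r\operatorname{ord}_Q$, put
$$a_w(\sigma)=r(\operatorname{ord}_Q\sigma+j).$$
By Riemann–Hurwitz, this number is unchanged under finite field extensions.

For a divisorial valuation $v$ of $K_1$ and $\sigma\in\mathcal F_{K_1}$, put $\|\sigma\|_v=\inf_w a_w(\sigma)$. Here $w$ runs over the divisorial valuations on the components of $\mathcal Y$ that restrict to $v$. We claim that
$$\|\sigma\|_v=\operatorname{ord}_v^V(\sigma\theta^{-m})+m\,a_v(\theta),\tag{3.1}$$
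where $\operatorname{ord}^V_v$ is the order of a rational section of $V$.

After rescaling and blowing up, $v=\operatorname{ord}_P$ for a prime divisor $P\subset T_1$. The right side is nonnegative exactly when $\sigma$ is a section of $m(K_{\mathcal Y}+\mathcal D+\pi^*P)$ over the generic point of $P$. That pair is lc and $\pi^*P$ is reduced, so this is equivalent to $\|\sigma\|_v\ge0$. If the right side is zero, then $a_w(\sigma)=0$ for some component $w$ of $\pi^*P$. Multiplying by powers of a uniformizer proves (3.1).

By (3.1) and the definition of $M_1$,
$$m\big(a_v(\theta)+v(M_1)\big)=\max_{\varphi(\sigma)\ne0}\big(\|\sigma\|_v-v(\varphi(\sigma))\big).\tag{3.2}$$
The right side is invariant under $\mathfrak g$. Hence $M_1$ descends to a ℚ-Cartier divisor on $T_1/\mathfrak g$. Let $M$ be its pullback to a resolution $T$, chosen so that
$$B:=-\operatorname{div}_T\theta-M$$
has snc support. Then $T\to\bar X$ is birational, $K_T+B+M=0$, and $M$ is tame by Lemma 3.1. If $v$ extends $\operatorname{ord}_E$ for a prime divisor $E\subset T$, the left side of (3.2) is $m(1-\operatorname{coeff}_EB)$.

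**Step 3: $B\le1$.** Since $(\bar Y,\bar\Delta)$ is lc, $\|s\|_v\ge0$ for every $v$. Take $\sigma=s$ in (3.2).

**Step 4: the pushforward of $B$ is at least $\Gamma$ near $x$.** Let $P\ni x$ be a prime divisor, with uniformizer $t$. Put $\gamma=\operatorname{coeff}_P\Gamma$ and $\lambda=m(1-\operatorname{coeff}_PB)$. Suppose that $\lambda>m(1-\gamma)$.

Let $\mathcal O_1$ be the integral closure of $R_P$ in $K_1$. The set
$$\Lambda=\{\sigma\in\mathcal F_{K_1}:\|\sigma\|_v\ge\lambda-1\text{ for all }v\text{ extending }\operatorname{ord}_P\}$$
is a $\mathfrak g$-stable $\mathcal O_1$-lattice. By (3.2), $\varphi(\Lambda)=t^{-1}\mathcal O_1$. Averaging over $\mathfrak g$ gives $\sigma\in\Lambda\cap(\mathcal F\otimes_RK)$ with $\varphi(\sigma)=t^{-1}$.

Let $Q\subset\bar Y$ be a prime divisor dominating $P$. Put $e=\operatorname{ord}_Qt$ and $\delta=\operatorname{coeff}_Q\bar\Delta$. Then $\operatorname{ord}_Q\sigma+m>e(m-1-m\gamma)$. Since $e\ge1$, this gives
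$$\operatorname{ord}_Q\sigma+m\delta>-1+m(\delta-e\gamma).$$
The left side is an integer. As $\operatorname{ord}_Qc\ge e\gamma$, we get $c^m\sigma\in\mathcal F_P$. If $y\in Q$, then $\delta\ge e\gamma$, so $\sigma/s$ is regular along $Q$.

The function $\sigma/s$ is also regular along the horizontal divisors through $y$. By normality, $\sigma/s\in\mathcal O_{Y,y}\otimes_RR_P$. Therefore $\sigma\in\mathcal N_P$, and $\varphi(\sigma)\in R_P$. This contradicts $\varphi(\sigma)=t^{-1}$.

**Step 5: conclusion.** Take $\Theta$ from Theorem C. Since $K_T+\Theta\sim_{\mathbb Q}0$, the pair $(T,\Theta)$ is the crepant pullback of its pushforward $(\bar X,\Theta_{\bar X})$. By Step 4, $\lceil-B^{<1}\rceil$ is exceptional over a neighbourhood of $x$, and $\Theta_{\bar X}\ge\Gamma$ there. So $\Theta_{\bar X}$ is the required lc boundary. ∎

## 4. Proof of Theorem B

Put $\mathcal L=\mathcal O(mL)$, and fix a surjection $\varphi:\pi_*\mathcal L\to\mathcal O(M)$. The divisor $M$ is nef by (F1b).

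### 4.1. Set-up

For $t\in T$, consider the unions of strata $U\subset\mathcal Y_t$ such that $\varphi_t$ vanishes on $H^0(I_U\otimes\mathcal L)$. By (F2), this collection is closed under intersection. Its smallest member $U(t)$ is the *support* of $\varphi_t$. We regard $\varphi_t$ as a nonzero functional on $H^0(U(t),\mathcal L)$.

A *base* is a smooth projective variety $W$ with a morphism to $T$. We keep the notation $\pi,L,M$ after pulling back. We always replace $W$ by a generically finite cover so that the strata of $\mathcal Y_W$ have geometrically irreducible generic fibres.

The symbol $W^\circ$ denotes a dense open set, shrunk when necessary, over which the strata and the constructions in (F3) and (F4) commute with taking fibres. They then commute with base changes meeting $W^\circ$; for $B_Z$, this is asserted only over $W^\circ$. The supports $U(w)$, for $w\in W^\circ$, are the fibres of a union of strata $U_W\subset\mathcal Y_W$. It is the smallest union of strata such that $\varphi$ factors through $\pi_*(\mathcal L|_{U_W})$.

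**Definition.** A stratum $Z\subset\mathcal Y_W$ is *constant* if there is an isomorphism $Z^\nu|_{W^\circ}\simeq Z_0\times W^\circ$ over $W^\circ$ under which $B_Z=B_0\times W^\circ$ and $p_Z$ factors through $Z_0$.

**Definition.** Let $U\subset\mathcal Y_t$ and $U'\subset\mathcal Y_{t'}$ be unions of strata. An isomorphism $\alpha:(U,\mathcal L)\to(U',\mathcal L)$ of schemes with line bundles is *admissible* if the following hold for every irreducible component $Z$ of $U$.

1. It carries $B_Z$ to $B_{\alpha Z}$.
2. For very general $z\in Z$, there is a crepant birational map $F(z)\dashrightarrow F(\alpha z)$ compatible with $\alpha$ through (2.1).

Inverses and composites of admissible isomorphisms are admissible.

### 4.2. Two finiteness statements

**Lemma 4.1.** *In the setting of (F4), there is a dense open set $Z^\circ\subset Z^\nu$ with the following property. For any klt Calabi–Yau pair $F_0$, the map $p_Z$ takes finitely many values on*
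$$\{z\in Z^\circ:F(z)\text{ is crepant birational to }F_0\}.$$

*Proof.* We may work on the Stein factorization of $g$. Take $Z^\circ$ smooth and so small that $p_Z$ is a morphism and the covers $\widetilde F(z)$ form a smooth projective family. Let $\mathbb H$ be the variation of their primitive middle cohomology, with integral coefficients modulo torsion.

Let $\Lambda$ be the smallest saturated Hodge substructure of $H^d(\widetilde F_0,\mathbb Z)/\text{torsion}$ containing the tautological form $\omega_0$. It is a birational invariant, together with its intersection form. It lies in primitive cohomology for every polarization, because $\omega_0$ does.

A crepant birational map $F_0\dashrightarrow F(z)$ lifts to the cyclic covers. It therefore gives an isometric Hodge embedding $j:\Lambda\to\mathbb H_z$, equivariant for the cyclic group. Such a $j$ is an integral Hodge class in $\operatorname{Hom}(\Lambda,\mathbb H_z)$, of norm $\operatorname{rank}\Lambda$.

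The locus of integral Hodge classes of bounded norm is an algebraic variety, finite over $Z^\circ$ [CDK, Theorem 1.1]. The equivariant isometries form a union of its connected components. On each of them, $j(\omega_0)$ is a flat generator of the Hodge line. So the canonical extension of that line has degree zero on the completion of every curve in the component. Hence $p_Z$ is constant on each of these finitely many components. ∎

**Lemma 4.2.** *A union of strata $U\subset\mathcal Y_t$ has only finitely many admissible automorphisms.*

*Proof.* Suppose not, and choose a countably infinite group of them. Let $\mathcal G$ be the identity component of its closure in the linear algebraic group $\operatorname{Aut}(U,\mathcal L)$. The intersection $\mathcal A$ of the chosen group with $\mathcal G$ is infinite and dense in $\mathcal G$.

The group $\mathcal G$ acts on the normalization of each component $Z$ and preserves $B_Z$. For very general $z$, the set $p_Z(\mathcal Az)$ is finite by Lemma 4.1. So $p_Z$ is $\mathcal G$-invariant, and $\mathcal G$ preserves a general moduli divisor $G$. The pair $(Z^\nu,B_Z+G)$ is stable, so $\mathcal G$ acts trivially on $Z$.

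Thus $\mathcal A$ acts on each $\mathcal L|_Z$ by scalars. By admissibility and (F5), only finitely many scalars occur. This contradicts the infinitude of $\mathcal A$. ∎

### 4.3. Constant strata

**Proposition 4.3.** *Let $U\subset\mathcal Y_W$ be a union of strata whose irreducible components are constant. After a finite étale cover of $W$, the following hold.*

1. *There is an isomorphism $(U,\mathcal L)\simeq(U_0,\mathcal L_0)\times W$.*
2. *The induced isomorphisms $U_w\to U_{w'}$ are admissible for $w,w'\in W^\circ$. If $W$ is a curve, they are admissible for all $w,w'$.*
3. *If $W$ is a curve and $Z'\times\{t\}\subset U_t$ is a stratum of $\mathcal Y_t$, then $Z'\times W$ is a stratum of $\mathcal Y_W$.*

*Proof.* (1) Let $Z$ be a component of $U$, and let $G$ be a general moduli divisor. Over $W^\circ$ we have $G=G_0\times W^\circ$.

Let $P$ be one of the finitely many prime divisors in $W\setminus W^\circ$. By (F1a) and (F4), the pair $(Z^\nu,B_Z+G+\pi^*P)$ is lc over the generic point of $P$. By uniqueness of stable limits, the birational map
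$$(Z^\nu,B_Z+G)\dashrightarrow(Z_0,B_0+G_0)\times W$$
is an isomorphism over that point. Both sides are equidimensional over $W$, so the map is an isomorphism in codimension one. Both log canonical divisors are relatively ample, so it is an isomorphism.

It follows that $L|_{Z^\nu}$ is ℚ-linearly equivalent to a pullback from $Z_0$. By the seesaw principle, $\mathcal L|_{Z^\nu}$ is a pullback from $Z_0$ twisted by a torsion line bundle on $W$. An étale cover removes the twist.

For $k\ge1$, consider the map
$$\pi_*\mathcal L^k\longrightarrow\bigoplus_Z\pi_*(\mathcal L^k|_{Z^\nu}).$$
Its target is a trivial bundle, and its image is $\pi_*(\mathcal L^k|_U)$ by (F2). A map from a nef bundle to $\mathcal O_W$ is either zero or surjective, as one sees on curves. Applying this to each constant functional on the target shows that the image is a constant subbundle. So the relative section algebra of $(U,\mathcal L)$ is constant. This proves (1).

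(3) By adjunction, a stratum of $\mathcal Y_t$ is a stratum of $(\mathcal Y_W,\mathcal D_W+\mathcal Y_t)$. If it lies in $Z$, then by (F4) it is the image of an lc centre of
$$\big(Z_0\times W,\ (B_0+G_0)\times W+Z_0\times\{t\}\big).$$
That centre has the form $Z_1\times\{t\}$, where $Z_1$ is a stratum of $(Z_0,B_0+G_0)$. The image of $Z_1\times W$ is the required stratum.

(2) Any two points of $W^\circ$ lie on a smooth curve, so we may assume that $W=C$ is a curve. Fix a component $Z$, with source $g:\mathcal S\to Z_0\times C$. The fibre $Z_t$ is reduced by (F2). It is a stratum of $\mathcal Y_t$, with normalization $Z_0$.

*The pairs $F$ and their residues.* For general $z\in Z_0$, let $(\mathcal S_z,D_z)$ be a connected component of $g^{-1}(\{z\}\times C)$. Let $\mathcal S_z\to C_z\to C$ be the Stein factorization. We have $K_{\mathcal S_z/C}+D_z\sim_{\mathbb Q}0$.

So the degrees of the ramification divisor of $C_z\to C$, the discriminant on $C_z$ and the moduli part on $C_z$ add up to zero. All three are nonnegative, so all vanish. In particular, every fibre has lc threshold one. This property persists under finite base change.

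By (F5), after a finite base change $C'\to C_z$, the family is generically a product $(F,D_F)\times C'$. Regard a generator $\omega$ of $m(K_F+D_F)$ as a rational section of $m(K_{\mathcal S_z/C'}+D_z)$. Its divisor is a combination of fibres. The coefficients vanish, because each fibre has lc threshold one on both models. The two models are therefore crepant birational.

The product with one fibre added is plt. Hence each fibre of $\mathcal S_z\to C'$ is irreducible, klt, and crepant birational to $(F,D_F)$, compatibly with $\omega$. By the adjunction property in (F3), a fibre over $t$ is the pair attached to the point $z$ of the stratum $Z_t\subset\mathcal Y_t$.

Under (2.1), $\omega$ corresponds to a nowhere vanishing section of the trivial bundle $\mathcal L|_{\{z\}\times C'}\otimes(\omega_{Z_0}|_z)^{-m}$. That section is constant. This proves the second condition for admissibility. It also shows that a component $\mathcal S'$ of $\mathcal S_t$ dominating $Z_0$ is, up to crepant modification, a source of $Z_t$.

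*The boundary.* Let $P\subset Z_0$ be a prime divisor, and put $c=1-\operatorname{coeff}_PB_0$. Work near the generic point of $P\times\{t\}$, where $p_Z$ is a morphism. There the divisor
$$(B_0+cP)\times C+Z_0\times\{t\}$$
is reduced and snc, with lc centre $P\times\{t\}$. By the canonical bundle formula, $(\mathcal S,D_{\mathcal S}+c\,g^*(P\times C)+\mathcal S_t)$ is lc there and has an lc centre over $P\times\{t\}$.

Apply adjunction to $\mathcal S'$, using (F3) on a dlt modification. Adding $c\,g^*P$ to the different on $\mathcal S'$ gives an lc pair with an lc centre over $P$. So the lc threshold of $g^*P$ on $\mathcal S'$ is exactly $c$. Thus $B_{Z_t}=B_0$ for every $t$. ∎

### 4.4. Variation of the support forces positivity

**Lemma 4.4.** *Let $Z\subset\mathcal Y_W$ be a stratum. After a generically finite base change, there are a surjection $u:W\to\overline W$ onto a projective variety and an ample ℚ-divisor $H$ on $\overline W$ such that:*

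1. *$Z$ is constant over each component of a general fibre of $u$;*
2. *$L|_{Z^\nu}-\pi^*u^*H$ is ℚ-linearly equivalent to an effective divisor.*

*Proof.* Choose $G$ as in (F4), with $H_a=\{\ell_a=0\}$. Take so many hyperplanes that the $\ell_a$ lie on no quadric in the dual projective space.

The generic fibre of $(Z^\nu,B_Z+G)\to W$ is a stable lc pair. After a base change, it extends to a stable family $(\mathcal Z,\mathcal E)\to W$. This family is pulled back, by a surjection $u_1:W\to W_1$, from a family of maximal variation. By (F1d), there are $j>0$ and an ample divisor $A_1$ on $W_1$ such that
$$j(K_{\mathcal Z/W}+\mathcal E)-\pi^*u_1^*A_1$$
has a nonzero section $\sigma$.

Let $Q\subset Z^\nu$ be a vertical prime divisor. By (F1a) and (F2), it dominates a prime divisor $P\subset W$ and has multiplicity one in $\pi^*P$. Near the generic point of $P$, regard $\sigma$ as a $j$-canonical form, and let $t$ be a uniformizer. Since $(\mathcal Z,\mathcal E+\pi^*P)$ is lc, $\operatorname{ord}_Q(\sigma/t^j)\ge-j$. So $\operatorname{ord}_Q\sigma\ge0$.

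We have $L|_{Z^\nu}\sim_{\mathbb Q}K_{Z^\nu/W}+B_Z+G$. Therefore
$$L|_{Z^\nu}-G^{\mathrm{vert}}-\tfrac1j\pi^*u_1^*A_1\tag{4.1}$$
is ℚ-linearly equivalent to an effective divisor.

Over a component of a general fibre of $u_1$, the pair $(Z^\nu,B_Z+G)$ is generically a product with fibre $Z_0$. Consequently $B_Z$ and each $p_Z^*H_a$ are generically products there.

Suppose first that $p_Z$ is constant on the general fibres of $\pi$. After blowing up $W$, we have $p_Z=u_2\circ\pi$ for a morphism $u_2$, and $G$ is the vertical pullback of an ample divisor. Then $u=(u_1,u_2)$ satisfies (1), and it satisfies (2) by (4.1).

Otherwise take $u=u_1$. It remains to show that the maps $p_w:Z_0\dashrightarrow\mathbb P^n$ agree for general $w,w'$ in such a component. The divisors $p_w^*H_a$ and $p_{w'}^*H_a$ coincide. So there are nonzero constants $c_a$ with
$$[\ell_a(p_{w'}(z))]_a=[c_a\ell_a(p_w(z))]_a .$$
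Choose general points $z_1,z_2$. Represent $p_w(z_i)$ and $p_{w'}(z_i)$ by vectors $\xi_i$ and $\eta_i$, scaled so that $\ell_a(\eta_i)=c_a\ell_a(\xi_i)$ for all $a$.

The quadric $\eta_1\xi_2-\eta_2\xi_1$ vanishes at every $\ell_a$, so it is zero. The vectors $\xi_1,\xi_2$ are not proportional, since $p_w$ is nonconstant. By unique factorization, $\eta_1$ is proportional to $\xi_1$. Thus $p_w=p_{w'}$. ∎

**Lemma 4.5.** *If $Z$ in Lemma 4.4 is a component of $U_W$, then $M-\epsilon u^*H$ is pseudoeffective for some $\epsilon>0$.*

*Proof.* Let $U'$ be the union of $\partial Z$ and the other components of $U_W$. By (F2), the ideal of $U'$ in $U_W$ is the ideal of $\partial Z$ in $Z$. By (F4) and the minimality of $U_W$, the map $\varphi$ induces a nonzero map
$$\pi_*\big(\mathcal J(B_Z+G)\otimes\mathcal L|_{Z^\nu}\big)\longrightarrow\mathcal O(M).$$

Choose $0\le E\sim_{\mathbb Q}L|_{Z^\nu}-\pi^*u^*H$. For small rational $\epsilon>0$, we have $\mathcal J(B_Z+G+\epsilon E)=\mathcal J(B_Z+G)$. Moreover,
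$$mL|_{Z^\nu}\sim_{\mathbb Q}K_{Z^\nu/W}+(B_Z+G+\epsilon E)+(m-1-\epsilon)L|_{Z^\nu}+\epsilon\pi^*u^*H.$$

Let $A$ be ample on $W$ and let $\delta>0$ be rational. Since $L$ is nef and relatively ample, $(m-1-\epsilon)L+\delta\pi^*A$ is ample. Represent it by a general divisor with small coefficients, and apply (F6) on a log resolution computing the multiplier ideal. We find that $M-\epsilon u^*H+\delta A$ is pseudoeffective. Now let $\delta\to0$. ∎

### 4.5. Verification of (T1)

Replace the given subvariety by a generically finite base $W$ on which Lemma 4.4 holds for all components of $U_W$. Let $u$ be the product of the resulting maps. By Lemma 4.5, $M-u^*H$ is pseudoeffective for some ample ℚ-divisor $H$ on the image of $u$.

On a component of a general fibre of $u$, Proposition 4.3 shows that $\mathcal O(M)$ becomes a quotient of a trivial bundle after a finite cover. So $M$ is semiample there.

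If it is not big there, then these fibres are covered by $M$-trivial curves. If it is big there, then $M+cu^*H$ is big for $c\gg0$. Adding $c(M-u^*H)$ shows that $M$ is big. This proves (T1).

### 4.6. Verification of (T2)

**Transport along a curve.** Let $C$ be a one-dimensional base with $\deg M=0$. By Lemma 4.5, the map $u$ of each component of $U_C$ is constant. So after a finite cover every component is constant, and $U_C\simeq U_0\times C$.

A degree zero line bundle quotient of a trivial bundle is a constant quotient. Hence $\varphi$ is a constant functional on $H^0(U_0,\mathcal L_0)$.

For any $t\in C$, we have $U(t)\subset U_0$, and $\varphi$ factors through $U(t)\times C$. This is a union of strata by Proposition 4.3(3). By minimality, $U(t)=U_0$.

Fix an $M$-class $\mathfrak C$ and a point $t_0\in\mathfrak C$. Composing along chains gives, for every $t\in\mathfrak C$,
$$\text{an admissible isomorphism }U(t_0)\to U(t)\text{ carrying }\ker\varphi_{t_0}\text{ to }\ker\varphi_t.\tag{4.2}$$

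**The class is closed.** Let $W$ be a base mapping onto an irreducible component of $\overline{\mathfrak C}$. We show that $M$ is numerically trivial on $W$.

The isomorphisms from $(U(t_0),\mathcal L)$ to the fibres of $(U_W,\mathcal L)$ over $W^\circ$ form a scheme of finite type. The closure in it of the isomorphisms (4.2) has a component dominating $W$. Replace $W$ by a smooth projective model of that component.

We now have a trivialization of $U_W$ over $W^\circ$. At the points of a countable Zariski dense set $\Sigma\subset W^\circ$, it restricts to isomorphisms as in (4.2).

Let $Z$ be a component of $U_W$, so that $Z^\nu|_{W^\circ}=Z_0\times W^\circ$. The divisor $B_Z$ has the same fibre at all points of $\Sigma$, so it is generically a product. For very general $z\in Z_0$, the pairs $F(z,w)$ with $w\in\Sigma$ are all crepant birational. By Lemma 4.1, $p_Z$ is constant on $\{z\}\times W^\circ$. Thus $Z$ is constant.

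Apply Proposition 4.3, and use from now on the product structure that it provides. The quotient $\varphi$ defines a morphism
$$\psi:W\to\mathbb P\big(H^0(U_0,\mathcal L_0)\big),\qquad\psi^*\mathcal O(1)=\mathcal O(M).$$
By (4.2) and Proposition 4.3(2), the values of $\psi$ on $\Sigma\cap W^\circ$ lie in one orbit of a group of admissible automorphisms. That group is finite by Lemma 4.2. So $\psi$ is constant and $M\equiv0$ on $W$.

Hence every component of $\overline{\mathfrak C}$ lies in $\mathfrak C$, and every curve in $\mathfrak C$ is $M$-trivial.

**The section.** An isomorphism (4.2) identifies the fibres of $\mathcal O(M)$ at $t_0$ and $t$. Let $r$ be the order of the group of admissible automorphisms of $U(t_0)$. The induced identification for $\mathcal O(rM)$ is independent of the choice.

A generator at $t_0$ therefore determines a nowhere vanishing set-theoretic section over $\mathfrak C$. On a finite cover of any curve in $\mathfrak C$, it is constant in the trivialization found above. So it is regular on the curve. This proves (T2) and Theorem B. ∎

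## 5. Proof of Theorem C

Put $S=B^{=1}$ and $A=\lceil-B^{<1}\rceil\ge0$. In this section, a stratum is $T$ or a component of an intersection of components of $S$. Write $\nu(Z)$ for the numerical dimension of $M|_Z$.

Blow up the proper strata in order of increasing dimension, and replace $B$ by its crepant pullback. It suffices to prove the theorem on this model. Its strata correspond to flags of old strata, and each maps onto the smallest member of its flag. So we may assume:

$(*)$ If $Z$ is a component of $E_1\cap\dots\cap E_r$, where the $E_j$ are components of $S$, then $\nu(Z)=\min_j\nu(E_j)$.

Let $S_i$ be the sum of the components $E$ of $S$ with $\nu(E)=i$. Define $S_{<i}$, $S_{\le i}$ and $S_{>i}$ similarly. Put $n=\nu(T)$, and set
$$T_i=S_{\le i},\quad Y_i=S_i,\quad S_i'=S_{>i}\qquad(i<n),$$
$$T_n=T,\quad Y_n=T,\quad S_n'=S_n .$$
Also put $T_{-1}=\emptyset$. By $(*)$, every stratum of the snc pair $(Y_i,S'_i|_{Y_i})$ has $\nu=i$. Every stratum of $(T,S)$ occurs in one of these pairs.

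For $k>0$ with $kM$ integral,
$$kM+A\sim_{\mathbb Q}K_T+S+\{B\}+(k+1)M.\tag{5.1}$$
We will lift sections of $kM+A$ along the chain $T_0\subset\dots\subset T_n$.

We use one consequence of (T2): **$M$ is torsion on every projective snc variety $F$ contained in an $M$-class.** Indeed, on each smooth component, the multiple in (T2) is numerically trivial and is trivial on a general complete intersection curve. By the Lefschetz theorem it is trivial. The given section is a constant multiple of a trivialization, as one checks on curves. So it is regular on each component, and hence on $F$.

### 5.1. A common Iitaka fibration

**Lemma 5.1.** *Let $Y$ be a connected component of $Y_i$. There exist a smooth projective variety $P$ of dimension $i$, a nef and big ℚ-divisor $D$ on $P$, an open set $Y^\circ\subset Y\setminus S_{<i}$, and a proper morphism $h:Y^\circ\to P^\circ$ onto a dense open subset of $P$, with the following properties.*

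1. *Every stratum of $(Y,S_i'|_Y)$ meets $Y^\circ$ and dominates $P$.*
2. *There is a sequence of blow-ups $\mu:T'\to T$, with centres over $Y\setminus Y^\circ$, such that the total transform of $\operatorname{Supp}B$ together with the exceptional divisors is snc. The map $h$ extends to a morphism $h:Y'\to P$ on the strict transform, and $\mu^*M|_{Y'}\sim_{\mathbb Q}h^*D$.*

*Proof.* **Individual strata.** Let $Z$ be a stratum of $(Y,S_i'|_Y)$, and let $Z\dashrightarrow\bar Z$ be the nef reduction of $M|_Z$ [B+]. This map is almost holomorphic, and its general fibres are connected and $M$-trivial. It contracts every $M$-trivial curve through a very general point.

By (T1), $M$ is big on a very general complete intersection in $Z$ of dimension $\dim\bar Z$. By (T2), $M$ is torsion on the general fibre, so it is ℚ-linearly equivalent to a vertical divisor. On an equidimensional model over a smooth base, a nef vertical divisor is a pullback, by Zariski's lemma. So $M|_Z$ is birationally the pullback of a nef and big divisor, and $\dim\bar Z=i$.

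Let $Z\subset Z'$ be two such strata. Since $\nu(Z)=i$, the stratum $Z$ meets the general fibre of $Z'\dashrightarrow\bar Z'$. This gives a dominant generically finite map $\bar Z\dashrightarrow\bar Z'$.

**A common base.** Choose a countable algebraically closed field $k_0\subset\mathbb C$ over which these data are defined. Include a decomposition of each big divisor as ample plus effective. Put $K_Z=k_0(\bar Z)$; in this proof the symbol denotes a field. For $Z\subset Z'$, we have a finite extension $K_{Z'}\subset K_Z$.

Consider the pairs $(Z,\iota)$, where $\iota:K_Z\to\mathbb C$ is a $k_0$-embedding. Take the equivalence relation generated by $(Z,\iota)\sim(Z',\iota|_{K_{Z'}})$, and fix a class $\mathfrak c$. Since $Y$ is connected, every $Z$ occurs in $\mathfrak c$.

*The class $\mathfrak c$ is finite.* Each $(Z,\iota)$ defines a $k_0$-generic point of $\bar Z$, with compact fibre $F_\iota\subset Z$. The fibres indexed by $\mathfrak c$ all lie in one $M$-class $\mathfrak C$. Every $M$-trivial curve in $Z$ that meets $F_\iota$ lies in $F_\iota$, by bigness on the base and genericity of the point. So $F_\iota$ is a connected component of $\mathfrak C\cap Z$. This set is closed by (T2), so it has finitely many connected components.

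Let $\Omega\subset\mathbb C$ be the compositum of the fields $\iota(K_Z)$ for $(Z,\iota)\in\mathfrak c$. The stabilizer $\mathfrak h$ of $\mathfrak c$ in $\operatorname{Aut}(\mathbb C/k_0)$ acts on $\Omega$ through a finite group. Put $\Omega_0=\Omega^{\mathfrak h}$.

An automorphism that sends one member of $\mathfrak c$ into $\mathfrak c$ belongs to $\mathfrak h$. Also, $\operatorname{Aut}(\mathbb C/k_0)$ acts transitively on the embeddings of each $K_Z$. It follows that $\Omega_0\subset\iota(K_Z)$, and that $\iota^{-1}:\Omega_0\to K_Z$ is independent of the choice of $(Z,\iota)\in\mathfrak c$. By Galois theory, $\mathfrak c$ consists of all the $\Omega_0$-embeddings of the fields $K_Z$.

Let $P$ be a projective model of $\Omega_0$. We have compatible dominant maps $Z\dashrightarrow P$. Over a small open set $P^\circ$, each is a proper morphism on an open set $Z^\circ\subset Z$. For $Z\subset Z'$ we have $Z\cap Z'^\circ=Z^\circ$, because both sets are identified with the closure of the graph in $Z\times P^\circ$. So the maps glue to a proper morphism $h:Y^\circ\to P^\circ$. This proves (1).

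**Descent of $M$.** The geometric generic fibre of $h$ is the connected snc variety $\bigcup_{\mathfrak c}F_\iota$. The divisor $M$ is torsion on it. After shrinking $P^\circ$, some multiple $rM$ has a nowhere vanishing section $\tau$ on $Y^\circ$, defined over $k_0$.

On each $Z$, the b-divisor $\frac1r\operatorname{div}\tau$ is the pullback of a nef and big ℚ-Cartier b-divisor $D_Z$ of $K_Z$. These b-divisors are compatible with the inclusions $K_{Z'}\subset K_Z$. Their pullbacks to $\Omega$ therefore coincide and are $\mathfrak h$-invariant. So they descend to a nef and big divisor $D$ on a suitable smooth model $P$.

A subvariety of $Y$ that meets $Y^\circ$ and dominates $P$ has $\nu\ge i$. So after shrinking $P^\circ$, the set $Y^\circ$ misses $S_{<i}$.

The graph of $h$ is dominated by a blow-up of $Y$ centred on $Y\setminus Y^\circ$. Principalizing the corresponding ideal on $T$ gives $\mu$. On each component of $Y'$, the section $\tau$ trivializes $r(\mu^*M-h^*D)$, after replacing $r$ by a multiple. These trivializations agree on the intersections, since every stratum of $Y'$ meets $Y^\circ$. This proves (2). ∎

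### 5.2. Lifting sections

**Lemma 5.2.** *For every $i$ and every $k>0$ with $kM$ integral, the restriction*
$$H^0(T_i,kM+A)\to H^0(T_{i-1},kM+A)$$
*is surjective.*

*Proof.* The kernel of the map of sheaves is $\mathcal K=\mathcal O_{Y_i}(kM+A-S_{<i})$. The sets $Y^\circ$ are open in $T_i$ and disjoint from $T_{i-1}$, so the obstruction to lifting vanishes on them. It therefore suffices to prove that
$$H^1(Y,\mathcal K)\to H^1(Y^\circ,\mathcal K)\tag{5.2}$$
is injective for each connected component $Y$ of $Y_i$.

Suppose $i<n$. Let $S''$ be the strict transform of $S'_i$ on $T'$. The map $\mu$ is an isomorphism over the generic point of every stratum of $(T,Y+S'_i)$. Hence
$$K_{T'}+Y'+S''+\Phi=\mu^*(K_T+Y+S'_i+\{B\})+E,$$
where $\Phi$ has coefficients in $[0,1)$ and $E$ is effective, integral and exceptional.

By the first part of (F7), $R^1\mu_*\mathcal O(E-Y')=0$, since this sheaf vanishes at all of its possible associated points. Thus $\mu_*\mathcal O_{Y'}(E)=\mathcal O_Y$. For $i=n$, omit $Y$ and $Y'$ from the displayed formula; the same equality of sheaves is then immediate.

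Put $\mathcal K'=\mu^*\mathcal K\otimes\mathcal O_{Y'}(E)$. Then $\mu_*\mathcal K'=\mathcal K$. By (5.1) and Lemma 5.1,
$$\mathcal K'\sim_{\mathbb Q}K_{Y'}+(S''+\Phi)|_{Y'}+(k+1)h^*D .$$
All strata of this snc pair dominate $P$. The Leray spectral sequences and (F7) give
$$H^1(Y,\mathcal K)\hookrightarrow H^1(Y',\mathcal K')=H^0(P,R^1h_*\mathcal K')\hookrightarrow H^0(P^\circ,R^1h_*\mathcal K').$$
This composite factors through (5.2), which is therefore injective. ∎

### 5.3. The boundary

**Lemma 5.3.** *There is a constant $c$ with the following property for all sufficiently large and divisible $k$. For every $q\in T$, with smallest stratum $Z\ni q$, there is $\sigma\in H^0(T,kM+A)$ such that $\operatorname{mult}_q(\sigma|_Z)\le c$.*

*Proof.* Put $i=\nu(Z)$, and let $Y$ be the connected component of $Y_i$ containing $Z$. Use the notation of Lemma 5.1.

Choose an effective Cartier divisor $D_0$ on $P$ such that $h^*D_0$ contains the subscheme $\mu^*S_{<i}|_{Y'}$. Since $D$ is nef and big, there is a fixed effective divisor $D_1\ge D_0$ such that $|kD-D_1|$ is free for all large and divisible $k$. This follows from Kodaira's lemma and Castelnuovo–Mumford regularity.

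Choose a point $q'$ over $q$ in the strict transform $Z'$ of $Z$. Choose a section of $kD-D_1$ not vanishing at $h(q')$. Regard it as a section of $kD$ and pull it back to $Y'$. Since $\mu_*\mathcal O_{Y'}=\mathcal O_Y$ by the preceding proof, it descends to a section of $\mathcal O_Y(kM-S_{<i})$.

Extend this section by zero to $T_i$, and multiply it by the canonical section of $A$. By Lemma 5.2, the result lifts to a section $\sigma$ on $T$. Then
$$\operatorname{mult}_q(\sigma|_Z)\le\operatorname{mult}_{q'}\big((h^*D_1+\mu^*A)|_{Z'}\big).$$
The divisor on the right does not depend on $k$, and there are finitely many strata. So these multiplicities are bounded. ∎

Choose $0<\delta<1$ such that the coefficients of $\{B\}$ are at most $1-\delta$. Take $k>c/\delta$ as in Lemma 5.3.

For $q$, $Z$ and $\sigma$ as in that lemma, the divisor $\frac1{1-\delta}\{B\}|_Z$ is an snc boundary. The divisor $\frac1{k\delta}\operatorname{div}(\sigma|_Z)$ has multiplicity at most one at $q$, so it is lc there. By convexity,
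$$\Big(Z,\ \{B\}|_Z+\tfrac1k\operatorname{div}(\sigma|_Z)\Big)$$
is lc at $q$. Repeated inversion of adjunction [Kwk] shows that $(T,S+\{B\}+\frac1k\operatorname{div}\sigma)$ is lc at $q$.

Let $\mathfrak b$ be the base ideal of $|kM+A|$. We have shown that $(T,S+\{B\},\mathfrak b^{1/k})$ is lc at every point. By Bertini's theorem on a log resolution, $(T,S+\{B\}+\frac1kG)$ is lc for a general $G\in|kM+A|$. Put
$$\Theta=B+\tfrac1k(G-A).$$
Then $K_T+\Theta\sim_{\mathbb Q}0$, and
$$B-A\le\Theta\le S+\{B\}+\tfrac1kG .$$
So $(T,\Theta)$ is sub-lc. This proves Theorem C, and completes the proof of Theorem A. ∎
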